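# Quantum Time-Space Tradeoffs for Convex Feasibility

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many queries and qubits a quantum computer needs to find a point of a convex set given by a separation oracle. The set lies in the unit ball of $\mathbb R^d$ and contains a ball of radius $\varepsilon$. Gradient descent solves this problem with $O(1/\varepsilon^2)$ queries and nearly linear memory. Cutting plane methods use only $O(d\log(d/\varepsilon))$ queries, but need roughly $d^2$ bits.

We prove that, for every constant $\gamma>0$, quantum algorithms with $d^{2-\gamma}$ qubits require $\Omega(1/\varepsilon^2)$ queries whenever $\varepsilon\ge 1/\mathrm{poly}(d)$, and $\varepsilon^{-2+o(1)}$ queries whenever $\varepsilon\ge 2^{-d^{o(1)}}$. Thus, from nearly linear to nearly quadratic space, classical gradient descent is an optimal quantum algorithm. Earlier quantum lower bounds for this problem did not depend on space.

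As in the classical $\varepsilon$-dependent tradeoffs, this result lets the oracle choose different separating hyperplanes at different steps. For a single fixed oracle, queried in superposition, we prove that $T$ queries and $S$ qubits must satisfy $TS=\Omega(d^3\log d)$ for $d\log d\le S\le d^2$. Hence nearly quadratic space is necessary to match cutting plane methods in that model as well.

Both proofs split a quantum computation into components in which a hidden Gaussian matrix appears only through phases, and bound each component by a determinant.

## 1 Introduction

Convex feasibility is one of the basic problems of optimization. An algorithm must find a point in an unknown convex set $K$, and whenever it proposes a point outside $K$ it receives a hyperplane separating that point from $K$. Linear programming, semidefinite programming and nonsmooth convex minimization all reduce to it, so a quantum advantage here would have broad consequences.

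Suppose that $K$ lies in the unit ball of $\mathbb R^d$ and contains a ball of radius $\varepsilon$. There are two main classical approaches. Gradient descent stores one vector and makes $O(1/\varepsilon^2)$ queries. Cutting plane methods, such as Vaidya's [Vai96], make $O(d\log(d/\varepsilon))$ queries but store at least $d$ vectors.

Woodworth and Srebro [WS19] asked, for convex minimization, whether this tension between queries and memory is inherent. Marsden, Sharan, Sidford and Valiant [MSSV22] showed that it is, and their polynomial tradeoff was strengthened in [BZJ23, CP23, MNS26]. For feasibility, Blanchard [Bla24] proved lower bounds that are polynomial in $1/\varepsilon$. His exponent approaches 2 for nearly linear memory and decreases as memory grows. For randomized algorithms it reaches 0 at $d^{5/4}$ bits. Yu and Blanchard [YB26] recently treated the regime $\varepsilon\le e^{-d}$. All of these results concern classical algorithms.

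The quantum query complexity of convex optimization has also been studied extensively, beginning with [AGGW20, CCLW20]. Van Apeldoorn, Gilyén, Gribling and de Wolf [AGGW20] showed that $\Omega(d)$ separation queries are needed when no interior point is known. Childs [Chi26] and Augustino et al. [ACF+26] proved nearly linear bounds for membership and evaluation queries. Garg, Kothari, Netrapalli and Sherif [GKNS21] ruled out a quantum speedup over gradient descent for nonsmooth minimization in dimension about $1/\varepsilon^4$. These bounds allow unlimited space, so none of them can exceed the cost of cutting plane methods.

This leaves open the quantum form of the memory question. Can a quantum computer with far fewer than $d^2$ qubits do better than gradient descent, or even match cutting planes? The possibility is not easy to dismiss, since a $d\times d$ matrix fits into the amplitudes of $O(\log d)$ qubits.

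We answer this question for the feasibility problem. With $d^{2-\gamma}$ qubits and any inverse-polynomial $\varepsilon$, the quantum query complexity is $\Theta(1/\varepsilon^2)$. To our knowledge, this is the first quantum time-space tradeoff for convex optimization. Table 1 compares our bounds with earlier ones.

| Oracle | Algorithm | Space | Lower bound on queries | Source |
|---|---|---|---|---|
| General | Deterministic | $d^{1+\delta}$, $\delta\le 1$ | $d^{-0.01\delta}\,\varepsilon^{-2\frac{1-\delta}{1+1.01\delta}+o(1)}$ | [Bla24] |
| General | Randomized | $d^{1+\delta}$, $\delta\le 1/4$ | $d^{-2\delta}\,\varepsilon^{-2(1-4\delta)+o(1)}$ | [Bla24] |
| General | **Quantum** | $d^{1+\delta}$, $\delta<1$ | $\Omega(\varepsilon^{-2})$ for $\varepsilon\ge d^{-O(1)}$ | Corollary 3.5 |
| General | **Quantum** | $d^{1+\delta}$, $\delta<1$ | $\varepsilon^{-2+o(1)}$ for $\varepsilon\ge 2^{-d^{o(1)}}$ | Corollary 3.5 |
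| Stationary | Randomized | $S$ | $\tilde\Omega(d^2/\sqrt S)$ | [MNS26] |
| Stationary | Quantum | unlimited | $\Omega(d)$ | [AGGW20] |
| Stationary | **Quantum** | $d\log d\le S\le d^2$ | $\Omega(d^3\log d\,/S)$ | Theorem 4.1 |

*Table 1. Lower bounds for convex feasibility. A stationary oracle always gives the same answer at the same point. The stationary bounds are for a sufficiently small inverse-polynomial $\varepsilon$. Our bounds for general oracles are matched by the algorithm in Appendix A.*

**Our tight lower bound and methods.** The standard route to quantum time-space tradeoffs [KŠW07] cuts a computation into short segments and removes the $S$ qubits entering each segment, at a cost of a factor $2^S$ in success probability [Aar05]. This works when a segment succeeds with probability far below $2^{-S}$, which usually requires a long output. (See [HHL26] for a discussion of this obstacle.) Here the output is a single vector, while $S$ may be nearly $d^2$.

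Our hard instance simplifies the layered construction of [Bla24]. Each layer has a hidden matrix, and the oracle tests queries against a small random sketch of that matrix. Sketches of lower layers change more often than those of higher layers. While one layer's sketch is in use, half of the matrix below it is invisible, so the algorithm has to rely on its memory to stay near the kernel of that half.

Classically, one shows that a small memory cannot yield many independent kernel vectors. Such arguments record several queries, or rerun the algorithm from the same memory state. Neither step is available for quantum algorithms: measuring one kernel vector may destroy the memory, and a superposition over the whole kernel takes only about as many qubits as one vector.

Instead, we bound the norm of the operator that describes success on all memory states at once. Smoothing the success condition with a Gaussian kernel makes this operator depend on the hidden matrix only through phases. A high power of it then splits into buckets indexed by sequences of lattice points, and each bucket is bounded by a determinant. Summing these determinants loses only a constant factor per dimension, which is what lets us reach the exponent 2.

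Several ingredients have precedents. Powers of a success operator underlie the alternating measurement method [MW05] and its application to quantum advice [Liu23]. Fourier analysis of a random input is the basis of Zhandry's recording technique [Zha19], and it is applied to real matrices in [Chi26, ACF+26]. Quantum one-way bounds for other search problems were recently obtained through matrix discrepancy [GLYZ26].

**Bounds for stationary oracles.** As in [Bla24, YB26], the result above lets the separating hyperplane depend on the step. Quantum oracles are more commonly taken to be one fixed function. For that model we prove $T=\Omega(d^3\log d\,/S)$. A feasibility bound of this order was known for deterministic classical algorithms [BZJ23].

The instance consists of a wall and a chain of hidden vectors, in the style of [Nem94, MSSV22]. The algorithm can now reach every row of the wall in superposition. To handle this we combine the determinant bound with the bucketing method of Beame, Kornerup and Whitmeyer [BKW24], which applies the triangle inequality to non-orthogonal components that each know nothing about a large part of the input.

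We do not know whether the $1/\varepsilon^2$ bound holds for stationary oracles. Our results also do not cover minimization with exact function values and subgradients, where the oracle is more informative.

## 2 Preliminaries

Logarithms are base 2. We write $|x|$ for the Euclidean norm, $\|A\|$ for the operator norm, and $\mathbb B$ for the unit ball of $\mathbb R^d$. A *Gaussian* vector or matrix has independent $N(0,1)$ entries.

**Proposition 2.1.**

(a) A Gaussian matrix with at most $a$ rows and at most $a$ columns has norm at most $3\sqrt a$, except with probability $e^{-a/2}$.

(b) A Gaussian vector $g\in\mathbb R^\ell$ has $\Pr[\,|g|\le\sqrt\ell/4\,]\le 2^{-\ell}$.

(c) Let $H$ be the first $\ell$ rows of a Haar-random orthogonal $2\ell\times2\ell$ matrix. For $c\neq0$ and $0<s\le1/2$, we have $\Pr[\,|Hc|\le s|c|\,]\le(2s)^\ell$.

(d) Let $F$ be an $m\times d$ matrix with $\|F\|\le1$. Let $B$ be an $h\times m$ Gaussian matrix, and let $Z$ be independent of $B$ with $h$ independent rows distributed as $N(0,I-F^TF)$. Then $Z+BF$ is Gaussian.

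*Proof.* Part (a) is standard [DS01]. Part (b) is the Chernoff bound $\Pr[|g|^2\le a\ell]\le(ae^{1-a})^{\ell/2}$ with $a=1/16$.

The probability in (c) equals $\Pr[(1-s^2)|g|^2\le s^2|g'|^2]$ for independent Gaussian vectors $g,g'\in\mathbb R^\ell$. By the exponential Markov inequality, this is at most $[(1-\theta s^2)(1+\theta(1-s^2))]^{-\ell/2}$ for $0\le\theta<s^{-2}$. Taking $\theta=(1-2s^2)/(2s^2(1-s^2))$ gives $(4s^2(1-s^2))^{\ell/2}$.

For (d), add the covariances. ∎

### 2.1 Space-bounded quantum algorithms for feasibility

**Instances.** A *separation oracle* for a convex set $K\subseteq\mathbb B$ is a map $O$ on $\mathbb B$. It returns $\mathsf{yes}$ if $x\in K$, and otherwise returns a vector $g$ with $\langle g,x-y\rangle>0$ for all $y\in K$. We do not normalize $g$, since normalizing can only remove information.

An *instance of accuracy $\varepsilon$* consists of a closed convex $K\subseteq\mathbb B$ containing a ball of radius $\varepsilon$, and separation oracles $O_1,O_2,\dots$ for $K$. All the oracles are fixed before the algorithm starts. The instance is *stationary* if they are all equal.

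**Algorithms.** An algorithm has an arbitrary finite set $\mathcal X\subset\mathbb B$ of query points and a memory of $S$ qubits, which includes any classical bits that it keeps. Step $t$ has three parts.

1. An isometry maps the memory to a query register with basis $\{|x\rangle:x\in\mathcal X\}$ and a work register of any finite size.
2. The unitary $\sum_x|x\rangle\langle x|\otimes U_t(x,O_t(x))$ is applied. Here $U_t$ is any measurable unitary-valued function chosen by the algorithm.
3. A quantum channel maps both registers back to $S$ qubits.

After $T$ steps, the algorithm performs part 1 of step $T+1$ and measures the query register. It *solves feasibility with accuracy $\varepsilon$* if, on every instance, the outcome lies in $K$ with probability at least $2/3$.

Part 2 includes standard and phase queries at any precision. It also includes computing an answer, using it to control a unitary, and uncomputing it. A changing oracle therefore cannot force a query to decohere. Our hard instances are drawn independently of the algorithm's coins, so the bounds also hold if the algorithm gets a finite read-only random string for free.

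We purify each channel using a fresh register that is never touched again. Let $\psi_t$ be the state after part 1 of step $t$. For $E\subseteq\mathcal X$, let $\Pi_E$ project the query register onto $E$. The *weight* of $E$ at step $t$ is $\|\Pi_E\psi_t\|^2$. In the analysis we also use a dummy answer $\bot$, with $U_t(x,\bot)=I$.

**Proposition 2.2 (hybrid argument [BBBV97]).** Suppose that two runs start in the same state and differ only in part 2, where they apply contractions $L_u$ and $L'_u$ at step $u$. Then
$$\|\psi_t-\psi'_t\|\le\sum_{u<t}\|(L_u-L'_u)\psi_u\|.$$
In particular, if their oracles agree outside a set $E_u$ at step $u$, then $\|\psi_t-\psi'_t\|\le2\sum_{u<t}\|\Pi_{E_u}\psi_u\|$.

In both of our constructions, $K$ is a ball centered in the kernel of a random matrix.

**Lemma 2.3.** Let $\varepsilon\le1/8$. Let $D$ be a random matrix with $d$ columns and at most $d/40$ rows, whose distribution is invariant under permuting columns. With probability at least $9/10$, there is an $x^*\in\ker D$ such that the ball $K$ of radius $\varepsilon$ about $x^*$ lies in $\mathbb B\cap\{x:x_1>1/2\}$.

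Moreover, if $Wx^*=0$ and $|Wx|>\varepsilon\|W\|$, then $W^TWx$ separates $x$ from $K$.

*Proof.* Let $\Pi$ project onto $\ker D$. By symmetry, $\mathbb E[1-|\Pi e_1|^2]\le1/40$. So $|\Pi e_1|^2\ge3/4$ with probability at least $9/10$. In that case $x^*=\frac34\Pi e_1/|\Pi e_1|$ has norm $3/4$ and first coordinate greater than $5/8$.

For $y\in K$ we have $|Wy|\le\varepsilon\|W\|$. Hence $\langle W^TWx,x-y\rangle\ge|Wx|(|Wx|-|Wy|)>0$. ∎

### 2.2 Phases of a Gaussian matrix

We will repeatedly use the identity
$$e^{-\beta|y|^2/2}=\mathbb E_{\xi\sim N(0,\beta I)}\,e^{i\langle\xi,y\rangle}.\tag{1}$$
It turns a smoothed test of whether $y$ is small into an average of phases. The next lemma bounds the amplitude that survives a sequence of such tests, whatever operations are applied between them.

**Lemma 2.4.** Let $B$ be an $h\times m$ Gaussian matrix and let $\Pi$ be a fixed orthogonal projection of rank $r$ on $\mathbb R^h$. Fix $c_1,\dots,c_k\in\mathbb R^m$, and let $\xi_1,\dots,\xi_k$ be independent $N(0,\beta I_h)$ vectors. If $v(\xi,\Pi B)$ takes values in the unit ball of a Hilbert space, then
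$$\mathbb E_B\Big\|\mathbb E_\xi\,e^{i\sum_j\langle\xi_j,Bc_j\rangle}\,v(\xi,\Pi B)\Big\|^2\le\det\Big(I+2\beta\sum_jc_jc_j^T\Big)^{-(h-r)/2}.$$

*Proof.* Condition on $\Pi B$ and absorb its contribution to the phase into $v$. The remaining phase is $e^{i\langle\Xi,B\rangle}$, where $\Xi=(I-\Pi)\sum_j\xi_jc_j^T$.

Expand the squared norm using an independent copy $\xi'$ of $\xi$, and average over $(I-\Pi)B$. The result is
$$\mathbb E_{\xi,\xi'}\,\langle v(\xi'),v(\xi)\rangle\,e^{-\|\Xi-\Xi'\|_F^2/2}\le\mathbb E_{\xi,\xi'}\,e^{-\|\Xi-\Xi'\|_F^2/2}.$$
In an orthonormal basis of the range of $I-\Pi$, the matrix $\Xi-\Xi'$ has $h-r$ independent normal rows, each with mean zero and covariance $\Sigma=2\beta\sum_jc_jc_j^T$. Each row contributes a factor $\det(I+\Sigma)^{-1/2}$. ∎

## 3 Quantum convex feasibility

**Theorem 3.1.** There is an absolute constant $C_0$ such that the following holds for every $\gamma\in(0,1)$, all sufficiently large $d$, and every $0<\varepsilon\le1/8$. Any quantum algorithm with $S\le d^{2-\gamma}$ qubits that solves feasibility with accuracy $\varepsilon$ makes
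$$T\ge\frac{1}{(C_0P)^P}\cdot\frac1{\varepsilon^2}\quad\text{queries, where}\quad P=\Big\lceil\frac{4\log(1/\varepsilon)}{\gamma\log d}\Big\rceil .$$

For inverse-polynomial $\varepsilon$, the number $P$ is bounded by a constant, and Proposition A.1 gives a matching classical algorithm.

The main work is in the following one-way communication bound, which we prove in Section 3.1. It says that $S$ qubits about a matrix $A'$ are not enough to find an approximate null vector of $A'$ that satisfies $\ell\gg S/h$ fresh linear constraints. Set $C_1=2^{23}$ and $C_2=2^{36}$.

**Lemma 3.2.** Let $n=2h\le d$, $h\ge C_2\ell$ and $S\le\ell h/C_2$. Fix an $n\times d$ matrix $A$ with $\|A\|\le3\sqrt d$. Let $A'$ and $G$ be independent Gaussian matrices of sizes $h\times d$ and $\ell\times n$.

Suppose that an $S$-qubit state depending only on $A'$ is measured with a POVM $\{M_{G,x}\}_{x\in\mathcal X}$ depending only on $G$. Then, with probability at least $1-3\cdot2^{-\ell}$, the outcome $x$ violates at least one of the conditions
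$$Ax\ne0,\qquad|GAx|\le\frac{9\sqrt\ell}{C_1}|Ax|,\qquad|A'x|\le\frac{\sqrt{\ell/d}}{C_1}|Ax|.\tag{2}$$

*Proof of Theorem 3.1 from Lemma 3.2.* Let $C$ be a sufficiently large absolute constant and put $C_0=2C^2$. At least one query is necessary, since $\mathbb B$ contains two disjoint balls of radius $\varepsilon$. So we may assume that $\varepsilon^{-2/P}>C_0P$. By the choice of $P$, we also have $\varepsilon^{-2/P}\le d^{\gamma/2}$.

**Parameters.** Set
$$\ell=\lceil Cd\,\varepsilon^{2/P}\rceil,\qquad h=\Big\lfloor\frac d{80P}\Big\rfloor,\qquad n=2h,\qquad b=\lfloor h/\ell\rfloor .$$
Then $Cd^{1-\gamma/2}\le\ell\le2Cd\varepsilon^{2/P}$ and $P\le d^{\gamma/2}$. For large $d$, this gives
$$CP\max\{\log d,\;S/d\}\le\ell\le\frac d{CP}.\tag{3}$$
Hence $h$, $\ell$ and $S$ satisfy the hypotheses of Lemma 3.2. Furthermore,
$$\frac{\varepsilon^{-2}}{(C_0P)^P}\le\Big(\frac d{320P\ell}\Big)^P\le b^P\le d^P\le2^{\ell/C}.$$
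It therefore suffices to show that every algorithm with $T+1\le b^P$ fails.

Define
$$\delta=9\varepsilon\sqrt{nd},\qquad\eta_p=\varepsilon\sqrt n\,\big(C_1\sqrt{d/\ell}\big)^p\quad(1\le p\le P).$$
These satisfy
$$\delta=\frac{9\sqrt\ell}{C_1}\eta_1,\qquad\eta_1\le\dots\le\eta_P\le\sqrt n\,(C_1/\sqrt C)^P\le\frac{\sqrt h}8.\tag{4}$$

**The instance.** Draw independent $n\times d$ Gaussian matrices $A_1,\dots,A_P$. For each $p$, divide the steps $1,\dots,b^P$ into consecutive *$p$-periods* of length $b^{p-1}$. Draw an independent $\ell\times n$ Gaussian *sketch* for each $p$-period. Let $G_{p,t}$ be the sketch of the $p$-period containing step $t$, and put $W_{p,t}=G_{p,t}A_p$.

At step $t$, the oracle applies the following tests to $x$ in order and stops at the first failure.

- Test 0 requires $x_1\ge1/2$. If it fails, the answer is $-e_1$.
- Test $p$, for $1\le p\le P$, requires $|W_{p,t}x|\le\delta$. If it fails, the answer is $W_{p,t}^TW_{p,t}x$.

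Apply Lemma 2.3 to the matrix obtained by stacking the $A_p$. Call the draw *valid* if the ball $K$ of that lemma exists and every $W_{p,t}$ has norm at most $9\sqrt{nd}$. By Proposition 2.1(a), the draw is invalid with probability at most
$$1/10+Pe^{-d/2}+Pb^Pe^{-h}=1/10+o(1).$$

For a valid draw, a point that passes all the tests receives $\mathsf{yes}$ if it lies in $K$, and $x-x^*$ otherwise. By Lemma 2.3, every point of $K$ passes all the tests and every answer is correct.

We analyze the *truncated run*, in which a point that passes all the tests receives $\bot$ instead. This run is defined for every draw, and its step $t$ depends on the draw only through $W_{1,t},\dots,W_{P,t}$.

**Claim 3.3.** Let $F_{p,t}$ be the set of $x$ that pass tests $1,\dots,p$ at step $t$ and have $|A_px|>\eta_p$. In the truncated run, the expected weight of $F_{p,t}$ at step $t$ is at most $(4p-3)2^{-\ell}$.

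*Proof of Claim.* We use induction on $p$. The sketch $G_{1,t}$ is independent of $A_1$ and $\psi_t$. By (4), every $x\in F_{1,t}$ has $A_1x\ne0$ and $|G_{1,t}A_1x|\le\frac{\sqrt\ell}4|A_1x|$. Proposition 2.1(b) then gives the case $p=1$.

Let $p\ge2$, and consider the $p$-period containing $t$. Its sketch is $G=G_{p,t}$. During this period, layer $p-1$ uses $b$ sketches, which have at most $h$ rows in total. Choose, as a function of these sketches, an $h$-dimensional subspace $Y\subset\mathbb R^n$ containing those rows. Let $A'$ be the $h\times d$ matrix that expresses the projection of $A_{p-1}$ onto $Y^\perp$ in an orthonormal basis.

Condition on all the sketches other than $G$, on all $A_q$ with $q\ne p-1$, and on the projection of $A_{p-1}$ onto $Y$. Then $A'$ and $G$ are independent Gaussian matrices, and two facts hold.

- The memory at the start of the period depends only on $A'$, because $G$ has not yet been used.
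- The oracles within the period depend only on $G$, because the sketches of layer $p-1$ vanish on $Y^\perp$.

Running from the start of the period and measuring the query register at step $t$ is therefore a POVM of the kind allowed in Lemma 3.2.

A point $x\in F_{p,t}\setminus F_{p-1,t}$ satisfies
$$|A_px|>\eta_p,\qquad|GA_px|\le\delta,\qquad|A'x|\le|A_{p-1}x|\le\eta_{p-1}.$$
By (4) and the definition of $\eta_p$, it satisfies (2) with $A=A_p$. Since $\|A_p\|\le3\sqrt d$ except with probability $e^{-d/2}\le2^{-\ell}$, such points have expected weight at most $4\cdot2^{-\ell}$. This completes the induction. ∎

Let $E_t$ be the set of points that pass all the tests at step $t$. Over the entire run, layer $P$ uses only $b$ sketches. So, as in the claim, there is an $h\times d$ Gaussian projection $A'$ of $A_P$ that is independent of the truncated run.

By (4), a point $x\in E_t\setminus F_{P,t}$ has $|A'x|\le\sqrt h/8\le\sqrt h\,|x|/4$. By Proposition 2.1(b), such points have expected weight at most $2^{-h}$. Hence $E_t$ has expected weight at most $4P2^{-\ell}$.

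For a valid draw, the real and truncated oracles agree outside $E_t$, and $K\cap\mathcal X\subseteq E_{T+1}$. By Proposition 2.2, the real run has success amplitude at most $2\sum_{t\le T+1}\|\Pi_{E_t}\psi_t\|$, where the $\psi_t$ are the states of the truncated run. This also bounds the success probability. Its expectation is at most
$$2b^P\sqrt{4P2^{-\ell}}=o(1).$$
So the algorithm succeeds with probability less than $2/3$ on some valid draw. ∎

### 3.1 Success probability of finding null vectors from quantum memory

Before giving the details, we describe the plan. We view the sketch $G$ as a random half of a sketch $G_0$ with $m=2\ell$ rows. We then give away all of $A'$ except an $h\times m$ matrix $B$ that acts on the vector $G_0Ax$.

After scaling and rounding, $G_0Ax$ becomes a lattice point $c\in\mathbb Z^m$, and a successful outcome $x$ amounts to a prediction of $Bc$. The point $c$ must nearly vanish on a random half of $\mathbb R^m$. So no particular $c$ can be used often, whatever the memory state is. The next lemma shows that a small quantum memory cannot make predictions that are spread out in this way.

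**Lemma 3.4.** Let $R\ge1$ and $h\ge2R^2m$. Let $\{M_x\}$ be a finite family of positive semidefinite operators on $S$ qubits. Give each $x$ labels $z_x\in\mathbb R^h$ and $c_x\in\mathbb Z^m$ with $|c_x|\le R\sqrt m$. Suppose that
$$\sum_{x:\,c_x=c}M_x\preceq\tau I\quad\text{for every }c .$$
For an $h\times m$ Gaussian matrix $B$, define
$$X(B)=\sum_x\exp\Big(-\frac{|z_x+Bc_x|^2}{2h}\Big)M_x .$$
Then $\mathbb E\|X(B)\|\le2^{2R^2S/h}\,8^m\,\tau$.

*Proof.* Let $\Lambda=\{c\in\mathbb Z^m:|c|\le R\sqrt m\}$. By (1) with $\beta=1/h$,
$$X(B)=\sum_{c\in\Lambda}\mathbb E_\xi\,e^{i\langle\xi,Bc\rangle}N_c(\xi),\qquad\text{where }N_c(\xi)=\sum_{x:\,c_x=c}e^{i\langle\xi,z_x\rangle}M_x .$$
For unit vectors $u$ and $v$, Cauchy–Schwarz gives
$$|\langle u,N_c(\xi)v\rangle|\le\sum_{x:\,c_x=c}\|M_x^{1/2}u\|\,\|M_x^{1/2}v\|\le\tau .$$
Thus $\|N_c(\xi)\|\le\tau$.

Let $k=\lfloor h/(2R^2)\rfloor$, so that $k\ge h/(4R^2)$, and fix a unit vector $v$. Expand $X(B)^kv$ into one bucket for each sequence $(c_1,\dots,c_k)\in\Lambda^k$. Applying the triangle inequality in $L^2$, and then Lemma 2.4 with $r=0$ to each bucket, gives
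$$\big(\mathbb E\|X(B)^kv\|^2\big)^{1/2}\le\tau^k\sum_{c_1,\dots,c_k\in\Lambda}(\det Q_k)^{-h/4},\qquad\text{where }Q_j=I+\frac2h\sum_{a\le j}c_ac_a^T.\tag{5}$$

We carry out this sum one lattice point at a time. Fix $c_1,\dots,c_{j-1}$ and write $Q=Q_{j-1}$. Then $Q\succeq I$ and $\operatorname{tr}Q\le m+2kR^2m/h\le2m$. By the AM–GM inequality, $\det Q\le2^m$.

When $c_j=c$, we have
$$\det Q_j=(1+s)\det Q,\qquad\text{where }s=\tfrac2h\,c^TQ^{-1}c\le\tfrac{2R^2m}h\le1 .$$
Since $1+s\ge e^{s/2}$ on $[0,1]$, it follows that
$$(\det Q_j)^{-h/4}\le(\det Q)^{-h/4}\,e^{-c^TQ^{-1}c/4}.$$

Every $y$ in the unit cube centered at $c$ satisfies $y^TQ^{-1}y\le2c^TQ^{-1}c+m/2$. These cubes tile $\mathbb R^m$, so
$$\sum_{c\in\mathbb Z^m}e^{-c^TQ^{-1}c/4}\le e^{m/16}\int_{\mathbb R^m}e^{-y^TQ^{-1}y/8}\,dy=e^{m/16}(8\pi)^{m/2}(\det Q)^{1/2}\le8^m .$$
The last step uses $e^{1/16}\sqrt{16\pi}<8$. Summing over $c_k,c_{k-1},\dots,c_1$ in turn, we find that (5) is at most $(8^m\tau)^k$.

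Finally, let $v$ range over an orthonormal basis. This gives
$$\mathbb E\|X(B)\|^{2k}\le\mathbb E\operatorname{tr}X(B)^{2k}\le2^S(8^m\tau)^{2k}.$$
The lemma follows by taking $2k$-th roots and applying Jensen's inequality. ∎

*Proof of Lemma 3.2.* Put $m=2\ell$ and $R_0=2^{16}$, so that $C_1=128R_0$.

We generate $G$ and $A'$ as follows. Draw an $m\times n$ Gaussian matrix $G_0$ and an independent Haar-random orthogonal $m\times m$ matrix, with top half $H$ and bottom half $H'$. Then $G=HG_0$ and $G'=H'G_0$ are independent Gaussian matrices.

Let $F=G_0A/(9\sqrt{nd})$. Except with probability $e^{-h}$, we have $\|F\|\le1$. In that case, set $A'=Z+BF$ as in Proposition 2.1(d), drawing $Z$ and $B$ independently of $(H,H')$ given $G_0$. Otherwise draw a fresh Gaussian matrix $A'$. Either way, $A'$ is Gaussian and independent of $(G,G')$.

The outcome $x$ is independent of $G'$, and $|G_0Ax|\ge|G'Ax|$. So by Proposition 2.1, except with total probability $e^{-h}+e^{-h/2}+2^{-\ell}\le2\cdot2^{-\ell}$, we have
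$$\|F\|\le1,\qquad\|B\|\le3\sqrt h,\qquad|G_0Ax|\ge\tfrac{\sqrt\ell}4|Ax|.\tag{6}$$
It remains to show that (2) and (6) hold together with probability at most $2^{-\ell}$.

Condition on $Z$ and on a value of $G_0$ with $\|F\|\le1$. For each $x$ with $Fx\neq0$, define
$$\mu_x=\frac{R_0\sqrt m}{|Fx|},\qquad y_x=\mu_xFx,\qquad z_x=\mu_xZx,$$
and let $c_x$ be a point of $\mathbb Z^m$ nearest to $y_x$. These labels depend on neither $B$ nor $H$. They satisfy
$$|c_x-y_x|\le\sqrt m/2\qquad\text{and}\qquad R_0\sqrt m/2\le|c_x|\le2R_0\sqrt m .$$

Suppose that (2) and (6) hold. Then $Fx\ne0$ and $\mu_x\le54R_0\sqrt{nd}/|Ax|$. Using $n\ell=mh$, we obtain
$$|Hy_x|=\frac{\mu_x|GAx|}{9\sqrt{nd}}\le\frac{54R_0}{C_1}\sqrt\ell\le\frac{\sqrt m}2,$$
$$|z_x+By_x|=\mu_x|A'x|\le\frac{54R_0}{C_1}\sqrt{n\ell}\le\frac{\sqrt{mh}}2 .$$
Replacing $y_x$ by $c_x$ gives
$$|Hc_x|\le\sqrt m\qquad\text{and}\qquad|z_x+Bc_x|\le2\sqrt{mh}.\tag{7}$$

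Now average the measurement over $H$, by setting
$$M_x=\mathbb E_H\big[\mathbf 1\{|Hc_x|\le\sqrt m\}\,M_{HG_0,\,x}\big].$$
For each label $c$ that occurs, Proposition 2.1(c) with $s=2/R_0$ gives
$$\sum_{x:\,c_x=c}M_x\preceq\Pr_H\big[|Hc|\le\sqrt m\big]\,I\preceq2^{-14\ell}I .$$

Under our conditioning, the memory is a state $\rho(B)$ that does not depend on $H$. The second condition in (7) makes the Gaussian kernel in $X(B)$ at least $e^{-2m}$. So (7) holds with probability at most
$$e^{2m}\,\mathbb E_B\operatorname{tr}\big(\rho(B)X(B)\big)\le e^{2m}\,\mathbb E_B\|X(B)\| .$$

Apply Lemma 3.4 with $R=2^{17}$ and $\tau=2^{-14\ell}$. Our hypotheses give $h\ge2R^2m$ and $2R^2S/h\le\ell$. The probability is therefore at most
$$e^{4\ell}\cdot2^\ell\cdot2^{6\ell}\cdot2^{-14\ell}\le2^{-\ell}.\qquad∎$$

### 3.2 Tight and exponential time-space tradeoffs

**Corollary 3.5.** Fix $\gamma\in(0,1)$. Let $T^*$ be the least number of queries with which a quantum algorithm using $d^{2-\gamma}$ qubits solves feasibility with accuracy $\varepsilon\le1/8$. As $d\to\infty$, the following hold.

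(a) If $\varepsilon\ge d^{-a}$ for a constant $a$, then $T^*=\Theta(1/\varepsilon^2)$. The implied constants depend only on $a$ and $\gamma$.

(b) If $\varepsilon\to0$ and $\log(1/\varepsilon)=d^{o(1)}$, then $T^*=\varepsilon^{-2+o(1)}$.

(c) If $\varepsilon=2^{-d^{\gamma/8}}$, then $T^*\ge2^{d^{\gamma/8}}$.

*Proof.* The upper bounds come from Proposition A.1. For the lower bounds we apply Theorem 3.1. Write $L=\log(1/\varepsilon)$.

In (a), we have $P\le\lceil4a/\gamma\rceil$.

In (b), either $P=1$ or $P\le8L/(\gamma\log d)$. In both cases $P\log(C_0P)=o(L)$.

In (c), for large $d$ we have $P\le5L/(\gamma\log d)$ and $C_0P\le d^{\gamma/8}$. So $P\log(C_0P)\le5L/8$, and $T^*\ge2^{2L-5L/8}$. ∎

In case (c), cutting plane methods use fewer than $d^2$ queries. Restricting the number of qubits therefore raises the query complexity from polynomial to $2^{d^{\Omega(1)}}$.

## 4 Quantum tradeoffs for stationary oracles

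In Section 3, the schedule of sketches kept half of a matrix hidden throughout each period. A stationary oracle has no schedule, and a single query in superposition may involve the whole matrix. We show that a tradeoff holds nevertheless.

**Theorem 4.1.** Let $d\log d\le S\le d^2$ and $\varepsilon\le d^{-61}$. Any quantum algorithm with $S$ qubits that solves all stationary feasibility instances of accuracy $\varepsilon$ makes $\Omega(d^3\log d\,/S)$ queries.

In particular, $\tilde O(d)$ queries require $\tilde\Omega(d^2)$ qubits. We have not optimized the exponent 61.

**Parameters.** We may take $\varepsilon=d^{-61}$ and $d$ large. Set
$$n=\Big\lfloor\frac d{80}\Big\rfloor,\quad k=4\Big\lceil\frac S{n\log d}\Big\rceil,\quad J=\Big\lfloor\frac nk\Big\rfloor,\quad w=\Big\lfloor\frac n{200}\Big\rfloor,\quad\kappa=d^{-8},\quad\delta=d^{-60}.$$
Then $320\le k\le n$ and $2^S\le d^{kn/4}$. Also $Jw=\Theta(d^3\log d\,/S)$ and $Jw\le d^2$.

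Fix unit vectors $g_1,\dots,g_N\in\mathbb R^n$, with $N=d^{32}$, such that for every $u\in\mathbb R^n$,
$$\Pr_{s\in[N]}\big[\,|\langle g_s,u\rangle|<d^{-15}|u|\,\big]\le d^{-14}.\tag{8}$$
Independent uniform unit vectors have this property with high probability. Indeed, each such slab has measure at most $\sqrt n\,d^{-15}$ on the sphere. Slabs have VC dimension $O(n)$, so their empirical measures are all within $O(\sqrt{n\log N/N})=o(d^{-15})$ of their true measures [VC71].

**The instance.** Draw an $n\times d$ Gaussian matrix $A$. Say that $s\in[N]$ is *good for $x$* if $|\langle g_s,Ax\rangle|\ge d^{-15}|Ax|$. For each $x\in\mathcal X$, independently choose a uniformly random good index $s(x)$.

Also draw $Jk$ independent *chain vectors* uniformly from $(\kappa\mathbb Z\cap[-1,1])^d$, and group them into $J$ consecutive *blocks* of size $k$.

The oracle applies the following tests to $x\in\mathcal X$ in order.

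- It tests whether $x_1\ge1/2$, and answers $-e_1$ on failure.
- It applies the *wall test* $|\langle A^Tg_{s(x)},x\rangle|\le\delta$.
- It tests whether $|\langle v,x\rangle|\le\delta$ for each chain vector $v$ in turn.

If the first failed test is $|\langle a,x\rangle|\le\delta$, the answer is $\langle a,x\rangle a$.

Apply Lemma 2.3 to the rows of $A$ together with the chain vectors. Call the draw *valid* if the ball $K$ exists and $\|A\|\le3\sqrt d$. This has probability at least $9/10-o(1)$.

For a valid draw, every tested vector has norm at most $d=\delta/\varepsilon$, so these answers are correct. Points that pass all the tests, and points outside $\mathcal X$, receive $\mathsf{yes}$ or $x-x^*$ as appropriate. This defines a single separation oracle.

**The truncated run.** Divide the steps into *windows* of length $w$. During window $i$, the truncated run uses only the first $i$ blocks, and it answers $\bot$ if all of its tests are passed. Let
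$$E_i=\{x\in\mathcal X:\ x_1\ge1/2\text{ and }|\langle v,x\rangle|\le\delta\text{ for all }v\text{ in block }i\}.$$
The key lemma says that one window is too short to get through one block.

**Lemma 4.2.** For every $i\le J$ and every step $t$ in window $i$, the truncated run satisfies $\mathbb E\|\Pi_{E_i}\psi_t\|\le d^{-5}$.

*Proof of Theorem 4.1 from Lemma 4.2.* Suppose that $T+1\le Jw$. For a valid draw, the real and truncated oracles agree outside $E_i$ during window $i$, and $K\cap\mathcal X\subseteq E_i$.

By Proposition 2.2, the probability that the draw is valid and the algorithm succeeds is at most $2Jw\,d^{-5}=o(1)$. So the algorithm fails on some valid draw. Hence every correct algorithm has $T\ge Jw$. ∎

### 4.1 The progress of a short quantum computation

The argument has three stages. First, we damp each query that passes the wall by a Gaussian kernel, which barely changes the state. Second, we split the state according to the times at which new chain vectors are reached. Components that skip many chain vectors are small because those vectors are fresh.

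Each remaining component passes the wall at many robustly independent points. In the third stage, we divide such a component into buckets that each see at most $w$ combinations of the rows of $A$. Lemma 2.4 makes every bucket small enough to pay both for the number of buckets and for the initial memory.

*Proof of Lemma 4.2.* Let $v_1,\dots,v_k$ be the vectors of block $i$, and let $V$ be the matrix with these rows. Let $\psi$ be the state of the memory and the purifying registers at the start of the window. It is independent of $V$.

**Damping.** We generate $s(x)$ in two steps. First draw $r(x)$ uniformly from $[N]$, independently of everything else. Then put $s(x)=r(x)$ if this index is good for $x$, and otherwise draw a fresh good index.

Let $\Delta$ be the set of $x$ for which $r(x)$ is not good. Given $A$, the set $\Delta$ is independent of $s$ and of the chain vectors, and hence of the truncated run. By (8), its expected weight at every step is at most $d^{-14}$.

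Let $\bar x$ be a point of $\delta\mathbb Z^d$ nearest to $x$. Put $\beta=d^{76}$ and
$$\varphi(x)=e^{-\beta|A\bar x|^2/2}.$$
The *damped run* starts from $\psi$ and differs from the truncated run in two ways. It uses $r$ in place of $s$. At each query, it also multiplies the amplitude of every $x$ that satisfies the wall inequality by $\varphi(x)$. Its query operators are contractions.

Suppose that $\|A\|\le3\sqrt d$ and that $x\notin\Delta$ satisfies the wall inequality. Then $|Ax|\le d^{15}\delta$, so $|A\bar x|\le2d^{-45}$ and $1-\varphi(x)\le2d^{-14}$. By Proposition 2.2, the damped state $\tilde\psi_t$ satisfies
$$\mathbb E\|\psi_t-\tilde\psi_t\|\le w\,(2d^{-7}+2d^{-14})+2e^{-d/2}\le d^{-6}.\tag{9}$$

**Histories.** In the damped run, give $x$ *level* 0 if it fails a test that precedes block $i$. Otherwise its level is the least $j$ with $|\langle v_j,x\rangle|>\delta$, or $k$ if there is no such $j$. A point of level $j\ge1$ is *strong* if $|\langle v_j,x\rangle|>\kappa$.

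Before each query of the window that precedes step $t$, decompose the query register by level and strength. In any resulting sequence, call a query a *record* if its level is positive and exceeds all earlier levels. A *history* $\mathfrak h$ lists the time, level and strength of every record. Each level occurs in at most one record, so there are at most $(2w+1)^k\le d^k$ histories.

Let $L_{\mathfrak h}$ be the damped evolution from the start of the window to step $t$, with the following projections inserted.

- At a record, project onto the specified level and strength.
- At any other query, project onto the levels that do not exceed the latest record. Before the first record, project onto level 0.

Then $\tilde\psi_t=\sum_{\mathfrak h}L_{\mathfrak h}\psi$.

**Claim 4.3.** If $\mathfrak h$ has fewer than $k/2$ strong records, then $\mathbb E\|\Pi_{E_i}L_{\mathfrak h}\psi\|^2\le(3\kappa)^{k/2}$.

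*Proof of Claim.* Fix $x$ with $x_1\ge1/2$. Given the other coordinates of $v_j$, the condition $|\langle v_j,x\rangle|\le\kappa$ allows at most 5 of the $2/\kappa+1$ values of its first coordinate. So this condition has probability at most $3\kappa$.

Condition on all the randomness except $V$. Consider a record of level $j'$, and let $j$ be the level of the previous record, or 0 if there is none. The vector just before this record's projection depends only on $v_1,\dots,v_j$, since the earlier projections and answers involve no other vectors of the block.

The projection keeps only points $x$ with $x_1\ge1/2$ and $|\langle v_a,x\rangle|\le\kappa$ for all $j<a<j'$. If the record is not strong, it also requires this for $a=j'$. These vectors $v_a$ are independent of each other and of the current state. So each such index multiplies the expected squared norm by at most $3\kappa$.

In the same way, the final projection $\Pi_{E_i}$ contributes a factor $3\kappa$ for each index above the last record. All other operations are contractions. We thus get one factor for every index that is not the level of a strong record. ∎

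**Claim 4.4.** If $\mathfrak h$ has at least $k/2$ strong records, then $\mathbb E\|L_{\mathfrak h}\|\le d^{-kn/2}$.

*Proof of Claim.* Condition on $r$ and on all the chain vectors. The matrix $A$ remains Gaussian. Since $\|V\|\le d$, Proposition 2.1(d) lets us write $A=Z+BV/d$, where $B$ is an $n\times k$ Gaussian matrix. Condition on $Z$ as well.

Label each query point $x$ with three items: the index $r(x)$, the vector $c(x)=V\bar x$, and a bit saying whether $x$ satisfies the wall inequality. The coordinates of $c(x)$ are multiples of $\kappa\delta=d^{-68}$ and have magnitude at most $2\sqrt d$. So there are at most $2Nd^{69k}\le d^{70k}$ labels.

Inserting a projection onto one label at each query writes $L_{\mathfrak h}$ as a sum of at most $d^{70kw}$ *buckets*. Fix a bucket $L$ that is not identically zero as a function of $B$. Let $r_u$ and $c_u$ be its labels at query $u$, and let $\mathcal U$ be the set of queries labeled as satisfying the wall inequality.

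We first show that the vectors $c_u$, for $u\in\mathcal U$, are robustly independent. Take $q=k/2$ strong records, at times $u_1<\dots<u_q$ and levels $j_1<\dots<j_q$. All these times lie in $\mathcal U$. Form the $q\times q$ matrix with entries $\Gamma_{ab}=(c_{u_a})_{j_b}$.

Rounding $x$ changes each $\langle v_j,x\rangle$ by at most $d\delta$. So the entries of $\Gamma$ below the diagonal have magnitude at most $2d\delta$, and its diagonal entries have magnitude at least $d^{-9}$. Its upper triangular part therefore has norm at most $d^2$ and determinant of magnitude at least $d^{-9q}$.

If $\sigma$ is the $(q/2)$-th largest singular value of that part, then $d^{-9q}\le(d^2\sigma)^{q/2}$, so $\sigma\ge d^{-20}$. The remainder of $\Gamma$ has norm at most $2d^2\delta$. Thus $\Gamma$ has $k/4$ singular values that are at least $d^{-21}$, and
$$\det\Big(I+\frac{2\beta}{d^2}\sum_{u\in\mathcal U}c_uc_u^T\Big)\ge(\beta d^{-44})^{k/4}=d^{8k}.\tag{10}$$

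Next we examine how $L$ depends on $B$. Let $\Pi$ project onto the span of the vectors $g_{r_u}$. Its rank is at most $w$. Within the bucket, all tests, answers and inserted projections depend on $B$ only through $\Pi B$.

The only other dependence is through the damping at the queries $u\in\mathcal U$. By (1), this damping equals
$$\varphi(x)=\mathbb E_{\xi_u}\,e^{i\langle\xi_u,Z\bar x\rangle}\,e^{i\langle\xi_u,Bc_u/d\rangle}.$$
The first factor is a diagonal unitary that does not involve $B$. The second is a scalar, because $c_u$ is fixed within the bucket.

So for each fixed unit memory vector $v$, the vector $Lv$ has the form required by Lemma 2.4. Using (10) and $n-w\ge n/2$, we get
$$\mathbb E_B\|Lv\|^2\le(d^{8k})^{-(n-w)/2}\le d^{-2kn}.$$
Summing over an orthonormal basis of the memory gives $\mathbb E_B\|L\|^2\le2^Sd^{-2kn}$. By the triangle inequality over the buckets,
$$\mathbb E\|L_{\mathfrak h}\|\le d^{70kw}\,2^{S/2}\,d^{-kn}\le d^{(0.35+0.125-1)kn}\le d^{-kn/2}.\qquad∎$$

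Claim 4.4 bounds an operator norm, so it applies to $\psi$ even though $\psi$ depends on $A$. Summing the bounds of the two claims over all histories and adding (9), we obtain
$$\mathbb E\|\Pi_{E_i}\psi_t\|\le d^{-6}+d^k(3\kappa)^{k/4}+d^k\,d^{-kn/2}\le d^{-5}.\qquad∎$$

## References

[Aar05] S. Aaronson. Limitations of quantum advice and one-way communication. *Theory of Computing* 1, 2005.

[ACF+26] B. Augustino, S. Chakrabarti, E. Fontana, D. Herman, J. L. Kim, G. Ozgul and N. Voronova. Near-optimal quantum lower bounds for convex optimization via Fourier rank. arXiv:2609.09035, 2026.

[AGGW20] J. van Apeldoorn, A. Gilyén, S. Gribling and R. de Wolf. Convex optimization using quantum oracles. *Quantum* 4, 2020.

[BBBV97] C. H. Bennett, E. Bernstein, G. Brassard and U. Vazirani. Strengths and weaknesses of quantum computing. *SIAM J. Comput.* 26(5), 1997.

[BKW24] P. Beame, N. Kornerup and M. Whitmeyer. Quantum time-space tradeoffs for matrix problems. STOC 2024. arXiv:2401.05321.

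[Bla24] M. Blanchard. Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. FOCS 2024. arXiv:2404.06720.

[BZJ23] M. Blanchard, J. Zhang and P. Jaillet. Quadratic memory is necessary for optimal query complexity in convex optimization: center-of-mass is Pareto-optimal. COLT 2023. arXiv:2302.04963.

[CCLW20] S. Chakrabarti, A. M. Childs, T. Li and X. Wu. Quantum algorithms and lower bounds for convex optimization. *Quantum* 4, 2020.

[Chi26] A. M. Childs. Quantum lower bounds for convex optimization and real matrix-vector query problems. arXiv:2609.05679, 2026.

[CP23] X. Chen and B. Peng. Memory-query tradeoffs for randomized convex optimization. FOCS 2023. arXiv:2306.12534.

[DS01] K. R. Davidson and S. J. Szarek. Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, vol. 1, 2001.

[GKNS21] A. Garg, R. Kothari, P. Netrapalli and S. Sherif. No quantum speedup over gradient descent for non-smooth convex optimization. ITCS 2021. arXiv:2010.01801.

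[GLYZ26] M. Gao, C. Liu, G. Yang and T. Zhang. Quantum communication lower bounds for search problems via matrix discrepancy. arXiv:2607.08517, 2026.

[HHL26] Z. Hao, Z. Huang and Q. Liu. On the need for (quantum) memory with short outputs. arXiv:2602.23763, 2026.

[KŠW07] H. Klauck, R. Špalek and R. de Wolf. Quantum and classical strong direct product theorems and optimal time-space tradeoffs. *SIAM J. Comput.* 36(5), 2007.

[Liu23] Q. Liu. Non-uniformity and quantum advice in the quantum random oracle model. EUROCRYPT 2023.

[MNS26] M. Menart, A. Nikolov and O. Shamir. Stronger memory-query tradeoffs for convex optimization: the limitations of subquadratic memory. arXiv:2607.24827, 2026.

[MSSV22] A. Marsden, V. Sharan, A. Sidford and G. Valiant. Efficient convex optimization requires superlinear memory. COLT 2022. arXiv:2203.15260.

[MW05] C. Marriott and J. Watrous. Quantum Arthur–Merlin games. *Computational Complexity* 14(2), 2005.

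[Nem94] A. Nemirovski. On parallel complexity of nonsmooth convex optimization. *J. Complexity* 10(4), 1994.

[Vai96] P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. *Mathematical Programming* 73, 1996.

[VC71] V. N. Vapnik and A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.* 16(2), 1971.

[WS19] B. Woodworth and N. Srebro. Open problem: the oracle complexity of convex optimization with limited memory. COLT 2019. arXiv:1907.00762.

[YB26] J. Yu and M. Blanchard. Exponential memory/query-complexity tradeoffs in high-accuracy feasibility problems. arXiv:2611.29320, 2026.

[Zha19] M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. CRYPTO 2019.

## Appendix A. A matching deterministic algorithm

We include the standard analysis of gradient descent with rounded iterates (see also [WS19]). It supplies the upper bounds in Corollary 3.5.

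**Proposition A.1.** There is a deterministic classical algorithm that solves feasibility with accuracy $\varepsilon$ using at most $2/\varepsilon^2+1$ queries and $O(d\log(d/\varepsilon))$ bits of memory.

*Proof.* Start at $x=0$, and stop when the answer is $\mathsf{yes}$. On any other answer, let $g$ be that answer scaled to unit length. Replace $x$ by $x-\varepsilon g$, project onto $\mathbb B$, and round each coordinate toward zero to a multiple of $\varepsilon^2/(10\sqrt d)$. Only the rounded point and a halting bit are stored.

Let $x^*$ be the center of a ball of radius $\varepsilon$ in $K$. Since $x^*+\varepsilon g\in K$, we have $\langle g,x-x^*\rangle\ge\varepsilon$. Hence
$$|x-\varepsilon g-x^*|^2\le|x-x^*|^2-\varepsilon^2 .$$
Projection does not increase the distance to $x^*$. Rounding moves the point by at most $\varepsilon^2/10$, so it increases the squared distance by less than $\varepsilon^2/2$.

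The squared distance starts at no more than 1 and falls by at least $\varepsilon^2/2$ after each unsuccessful query. So there are at most $2/\varepsilon^2$ such queries. ∎
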